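\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Definition}[theorem]{Definition}
\newcommand{\Proof}{\smallskip\noindent\textit{\textbf{Proof}}\quad}
\newcommand{\Proofof}[1]{\medskip\noindent\textit{\textbf{Proof of #1:}}\quad}
\newcommand{\QED}{\hfill\ensuremath{\blacksquare}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\KL}{\operatorname{KL}}

\begin{document}

\title{Approximate Maximum Flow on Separable Graphs in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a $1-\eps$ approximate maximum flow in an undirected graph with $m$
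edges and arbitrary capacities can be found in $O(m\log^{O(1)}(1/\eps))$ time,
given a recursive structure of $O(n^{\beta})$-vertex separators for any fixed
$\beta<1$. The bound has no logarithmic factor in the size of the graph, so it
is optimal for fixed $\eps$. It holds with multiple sources and sinks. For
planar graphs, minor-free graphs and grids of fixed dimension, the separators
need not be given. The previous bounds for separable graphs, and the recent ones
for general graphs, all carry powers of $\log n$.

The algorithm writes flow conservation as a sparse linear system over a
hierarchy of vertex sparsifiers. It projects onto this system with an
accelerated coordinate method whose cost per variable does not depend on the
number of variables.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The fastest maximum flow algorithms are those for planar graphs. With one source
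and one sink, an exact flow takes $O(n\log\log n)$ time in undirected planar
graphs \cite{INSW11} and $O(n\log n)$ time in directed ones \cite{BK09}. Many
sources and sinks can be handled in $O(n\log^3 n)$ time \cite{BKMNW11}. Chang,
Krauthgamer and Tan \cite{CKT22} approximate the minimum $s$-$t$ cut of an
undirected planar graph in linear time for fixed $\eps$. These algorithms depend
on the embedding, and do not apply to minor-free graphs or to the
three-dimensional grids used in image processing.

Miller and Peng \cite{MP13} worked with separators alone. They combined the
electrical flow method of Christiano et al.\ \cite{CKMST11} with vertex
sparsifiers for the groups of an $r$-division. With $O(\sqrt n)$ separators this
gives a $1-\eps$ approximate flow in $\tilde O(m^{6/5}\eps^{-6.1})$ time, and it
gives smaller gains for separators of size $n^\beta$ with $\beta<2/3$.

This bound has since been improved on all graphs. Approximate undirected flows
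take nearly-linear time \cite{She13,KLOS14,Pen16,She17}, and the smallest
logarithmic factors we know of are in Vaughn's bound \cite{Vau26},
\[
O\left(m\log^5 n\log\log n/\sqrt{\eps}+m\log^3 n\log\log n/\eps\right).
\]
For exact flows with polynomially bounded integer data, Dong et al.\
\cite{DGGLPSY22} obtained $\tilde O(m+m^{1/2+\beta})$ time on separable graphs.
On general graphs Chen et al.\ \cite{CKLPPS22} obtained $m^{1+o(1)}$, and very
recently Wice \cite{Wic26} obtained $m\log^{O(1)}n$. What separators can still
offer is therefore the removal of the factors of $\log n$. We remove all of
them, for every $\beta<1$, and keep the dependence on the accuracy
polylogarithmic. The recursive divisions in the statement are defined in
Section~\ref{sec:divisions}. Separators of size $O(n^\beta)$ give exponent
$\delta=1-\beta$.

\begin{theorem}
\label{thm:main}
Fix $0<\delta<1$. Suppose we are given an undirected graph with $m$ edges and
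positive capacities, a recursive division of it with exponent $\delta$, vertices
$s,t$, and $0<\eps\le 1/2$. In $O(m\log^{O(1)}(1/\eps))$ time we can compute a
feasible $s$-$t$ flow whose value, with probability at least $2/3$, is at least
$1-\eps$ times the maximum.
\end{theorem}

The exponent of the logarithm is an absolute constant. A super source and a
super sink add two boundary vertices to each group, so the theorem includes
multiple sources and sinks. Grids are divided into subcubes, and
Appendix~\ref{sec:minorfree} computes a recursive division of a minor-free graph
in linear time. On these families the graph is the only input needed. To our
knowledge, linear time for fixed $\eps$ is new for three-dimensional grids, for
minor-free graphs, and for planar graphs with multiple sources and sinks. For
separable graphs as a class, the bound improves on all those above whenever
$\eps\ge 2^{-(\log n)^{c}}$, for a constant $c>0$. For $\eps=n^{-\Theta(1)}$ it
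has the same form as Wice's bound, and we claim no improvement there.

Our outer structure follows \cite{MP13} in replacing groups of edges by vertex
sparsifiers. We do so at many scales, as in the linear-time planar algorithms
for shortest paths \cite{HKRS97} and Laplacian systems \cite{KM07}. Errors in
conservation are measured with Sherman's congestion approximators \cite{She13}.
The route to high accuracy is due to Wice \cite{Wic26}. He showed that in a long
step of the logarithmic barrier the target stays within small $\ell_1$ distance,
and that an accelerated coordinate method with adaptive sampling can reach it
using one static congestion approximator. His coordinates are cuts. Ours are
edges, as in the work of Sidford and Tian \cite{ST18}.

Two further ideas remove the dependence on $n$. The first is a coordinate method
that enforces every constraint by a barrier, so that it needs neither a softmax
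over all constraints nor a union bound. The second concerns the congestion
approximators of polylogarithmic quality, whose fast constructions are
randomized. We build them on many small groups, and cannot afford to make all of
them correct. We show that the error from the incorrect ones decreases
geometrically under repeated projection, and remove what is left with
deterministic approximators.

Section~\ref{sec:background} fixes notation and states the results we cite.
Section~\ref{sec:overview} states the components of the algorithm, which are
analyzed in Sections~\ref{sec:using} and~\ref{sec:converting} and in
Appendices~\ref{sec:solver} and~\ref{sec:sparsify}. Section~\ref{sec:comments}
lists what remains open.

\section{Background and Notations}
\label{sec:background}

Operations and inequalities on vectors are entrywise, and ``within $\tau$''
refers to the $\ell_\infty$ norm. We write $\polylog x$ for $O(\log^C x)$ with an
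absolute constant $C$. Constant factors may depend on the constants of the
division. Arithmetic on reals, rounding, $\exp$, $\log$ and drawing a uniform
number from $[0,1]$ take unit time.

\subsection{Flows and Circulations}

The input graph $G=(V,E)$ is connected and has capacities $c>0$. Edges are
oriented arbitrarily, and a flow is any vector $f$ on the edges. Its
\textbf{demand} is the vector of net outflows and its \textbf{congestion} is
$\|f/c\|_\infty$. A \textbf{circulation} is a flow with zero demand. Let
$\capa(X)$ be the capacity of the cut around a vertex set $X$. The least
congestion of a flow with demand $d$ in a graph $H$ is
$\opt_H(d)=\max_X|d(X)|/\capa(X)$. The \textbf{defect} of a flow with demand $d$
is $\opt_H(d)$. We route demands with the algorithm of Peng \cite{Pen16}, in the
form for arbitrary capacities given by Vaughn \cite{Vau26}.

\begin{lemma}
\label{lem:route}
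Given a graph $H$ with $k$ edges and a demand $d$ with $\opt_H(d)<\infty$, in
$k\polylog k$ time one can find, with probability at least $1/2$, a flow with
demand $d$ and congestion at most $2\opt_H(d)$.
\end{lemma}

When an upper bound on $\opt_H(d)$ is known, we repeat this routine until it
returns a flow within twice that bound. The expected time is $k\polylog k$.

\subsection{Tree Sparsifiers}

A \textbf{tree sparsifier} of quality $\alpha$ for a connected graph $H$ is a
capacitated tree containing $V(H)$ with the following property. For every
$X\subseteq V(H)$, the minimum cut in the tree between $X$ and $V(H)\setminus X$
has capacity between $\capa(X)$ and $\alpha\capa(X)$.

\begin{lemma}
\label{lem:trees}
Let $H$ have at most $K$ edges, with capacities in $[1,K^{O(1)}]$. Tree
sparsifiers for all its components can be found
\begin{enumerate}
\item deterministically, with quality $K^{o(1)}$, in $K^{1+o(1)}$ time
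\cite{BCKLMPS24};
\item with probability at least $1/2$, with quality $\polylog K$, in
$K\polylog K$ time \cite{RST14,Pen16,Vau26}.
\end{enumerate}
\end{lemma}

The cited results concern one connected graph. To apply them, join each
component to a new vertex by a unit edge, and pad to $\Theta(K)$ edges with
pendant edges. Then restrict the tree to each component and suppress auxiliary
vertices of degree two, keeping the smaller capacity. The resulting trees have
$O(K)$ edges in total, and their capacities can be clamped to $[1,K^{O(1)}]$.

\subsection{Recursive Divisions}
\label{sec:divisions}

A \textbf{group} is a set $P$ of edges. Its \textbf{boundary} $\partial P$ is the
set of vertices that meet both $P$ and $E\setminus P$. Let $r_j=2^{2^j}$, and let
$J\ge1$ be least with $r_J\ge m$.

\begin{Definition}
A recursive division with exponent $\delta$ is a sequence of partitions
$\cD_1,\ldots,\cD_J=\{E\}$ of $E$ into groups, each refining the next. Every
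group of $\cD_j$ has $O(r_j)$ edges, and for $j<J$,
\[
\sum_{P\in\cD_j}(1+|\partial P|)=O(m/r_j^{\delta}).
\]
\end{Definition}

Cutting a recursive $O(n^\beta)$-separator tree at the sizes $r_j$ gives exponent
$1-\beta$, by the usual count of separator vertices \cite{Fre87}. The input of
\cite{MP13} is an $r$-division with $r\ge m^{2/5}$ and a separator tree for each
group. Repeating that division at the levels with $r<r_j<m$ gives exponent $1/5$.

\subsection{Divergences}

For a parameter $0<\kappa\le1$ let $\phi(x)=\kappa x\ln x-\ln x$. Its Bregman
divergence is
\[
D(x,y)=\kappa\KL(x,y)+\frac xy-1-\ln\frac xy,
\qquad\text{where }\KL(x,y)=x\ln\frac xy-x+y .
\]
On vectors these quantities are summed over the entries. We have the identity
\begin{equation}
\label{eq:three}
\langle\phi'(y)-\phi'(z),\,y-x\rangle=D(x,y)+D(y,z)-D(x,z).
\end{equation}
For scalars, $\KL(x,y)\ge(x-y)^2/(2\max(x,y))$. Hence
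$|x-y|\le2\KL(x,y)+\sqrt{2\KL(x,y)\min(x,y)}$, and for $0<\tau\le1$,
\begin{equation}
\label{eq:pinsker}
|x-y|\le 3\KL(x,y)/\tau+\tau\min(x,y).
\end{equation}

\section{Overview of Our Algorithms}
\label{sec:overview}

We solve a more general problem, in which edges have lower and upper bounds.
Theorem~\ref{thm:main} follows by adding an edge from $t$ to $s$ and searching
for its flow.

\begin{theorem}
\label{thm:circulation}
Given $G$, a recursive division, $0<\eps\le1/2$, and bounds
$-c\le\ell\le u\le c$ that are met by some circulation, we can find a circulation
$f$ with $\ell-\eps c\le f\le u+\eps c$ in $m\polylog(1/\eps)$ expected time.
\end{theorem}

It will suffice to treat lower bounds. The algorithm runs in phases, each of
which halves their violation. A phase measures flows in units of the current
slacks $a$. For a number $L$ that exceeds a suitable constant, these satisfy
$100c/L\le a\le Lc/100$. Define
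\begin{equation}
\label{eq:setting}
f(x)=\ell+a(x-1),\qquad
\cA=\{x: f(x)\text{ is a circulation}\},\qquad
\bar x=50+2c/a .
\end{equation}
Then $\bar x+1\le L$, and $|f(x)|\le Lc$ whenever $0\le x\le\bar x+1$. The cost of
a phase is governed by the $\ell_1$ norm of a solution $x^*$. To keep this norm
small in the next phase, the output must be large where $x^*$ is large, although
$x^*$ is unknown.

\begin{lemma}
\label{lem:phase}
Suppose $x^*\in\cA$ and $1\le x^*\le\bar x$. In $\|x^*\|_1\polylog L$ expected
time, \textsc{Phase} returns $x\in\cA$ with $1/2\le x\le\bar x+1$ and
\[
\E\sum_e x^*_e/x_e\le\|x^*\|_1/4+O(m).
\]
\end{lemma}

The exact projection of the constant vector $50$ onto the feasible set, with
respect to $D$, would have this property. We approach it by a sequence of
approximate projections. Within a phase we set $\kappa=1/(50\ln L)$ and
$N=\lceil(85/\delta)\log_2L\rceil$.

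\begin{lemma}
\label{lem:project}
Let $Q$ be a box inside $\{x:1/2\le x\le\bar x+1/2\}$, let $z\in Q$, and let
$L^{-90/\delta}\le\tau\le1/4$. Suppose $\cA\cap Q$ is nonempty. Then
$\textsc{Project}(Q,z,\tau)$ returns a point $y$ within $\tau$ of $Q$ and a point
$\hat y\in\cA$ such that:
\begin{enumerate}
\item for every edge, $|y_e-\hat y_e|\le12L^3$ and $\E|y_e-\hat y_e|\le\tau$;
\item for every $x\in\cA\cap Q$,
\[
\E[D(x,y)+D(y,z)]\le(1+1/N)D(x,z)+\tau^2m,
\]
and the expected time is at most $(\|z\|_1+D(x,z)/\tau^2)\polylog L$.
\end{enumerate}
\end{lemma}

Projections are computed by the following solver for sparse systems, which is
analyzed in Appendix~\ref{sec:solver}.

\begin{theorem}
\label{thm:solver}
Let $p\ge100$, $1/p\le\kappa\le1$ and $2^{-p}\le\tau\le1/4$. Let $Q$ be a box with
all coordinates in $[1/2,2^p]$, and let $z\in Q$. Let $Ax\le b$ be a system that
includes the inequalities defining $Q$ and has $Az\le b+2^p$. Suppose each
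variable $e$ is given a \textbf{width} $n_e\ge p$ such that
\begin{itemize}
\item $e$ occurs in at most $n_e$ rows, each with at most $n_e^p$ nonzero entries;
\item every row $i$ has $\sum_e|A_{ie}|/n_e\le1$.
\end{itemize}
Put $\mu_e=n_e^{20}$, $M=\sum_e\mu_e$ and $D_\mu(x,y)=\sum_e\mu_eD(x_e,y_e)$. Any
output $y$ of \textsc{Solve} is within $\tau$ of $Q$ and has $Ay\le b+2\tau$. For
every $x$ with $Ax\le b$,
\[
\E[D_\mu(x,y)+D_\mu(y,z)]\le(1+1/p)\left(D_\mu(x,z)+\tau^2M\right),
\]
and the expected time is at most
$p^{O(1)}\left(\sum_e\mu_ez_e+D_\mu(x,z)/\tau^2\right)$.
\end{theorem}

A congestion approximator for all of $G$ would give every variable a width that
grows with $n$. We use the division to build a system in which few variables
have large width. This takes two local constructions, both proved in
Appendix~\ref{sec:sparsify}.

\begin{lemma}
\label{lem:sparsifier}
Given a graph $H$ with $k$ edges and a set $Z$ of terminals, we can compute
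deterministically in $k^{1+o(1)}$ time a graph $H'$ with $O(|Z|)$ edges, on $Z$
and new vertices, such that
$\opt_{H'}(d)\le\opt_H(d)\le k^{o(1)}\opt_{H'}(d)$ for all demands $d$ supported
on $Z$.
\end{lemma}

\begin{Definition}
\label{dfn:tester}
A \textbf{tester} for $H$ with error $\zeta$ is a matrix $R$ whose rows have
$\ell_1$ norm at most $1$, such that
$\|R(f/c)\|_\infty\le\zeta\|f/c\|_\infty$ for every circulation $f$. It has
quality $\Gamma\geq 1$ if every flow $f$ has defect at most
$\Gamma(\|R(f/c)\|_\infty+\zeta\|f/c\|_\infty)$.
\end{Definition}

\begin{lemma}
\label{lem:tester}
Let $H$ have $k$ edges, let $\zeta\le1/2$, and put $K=4k\log_2(1/\zeta)$. A tester
with error $\zeta$ and $O(\log(1/\zeta)\log^3K)$ nonzero entries per column can be
computed deterministically, with quality $K^{o(1)}$, in $K^{1+o(1)}$ time. Such a
tester can also be computed in $K\polylog K$ time so that it has quality
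$\polylog K$ with probability at least $1/2$.
\end{lemma}

We now define the hierarchy. Let $G_0=G$. For $P\in\cD_j$, let $G_{j-1}[P]$ be $P$
itself if $j=1$, and otherwise the union of the graphs $H_{P'}$ over the groups
$P'\subseteq P$ of $\cD_{j-1}$. Let $H_P$ be the result of
Lemma~\ref{lem:sparsifier} on $G_{j-1}[P]$, with its vertices in $\partial P$ as
terminals. Let $G_j$ be the union of the $H_P$ over $P\in\cD_j$. We write $c$ for
the capacities at every level.

The graph $G_j$ has $O(m/r_j^\delta)$ edges, $G_J$ is empty, and $G_{j-1}[P]$ has
$O(r_j)$ edges. So the sparsifiers of level $j$ lose a factor of at most
$\alpha_j=r_j^{o(1)}$. Since $\log r_j$ doubles with $j$, we also have
\[
\bar\alpha_j:=\prod_{1\le i\le j}8\alpha_i=r_j^{o(1)}.
\]
The boundaries at each level are found from those of the level below. The
hierarchy is therefore built, once, in time
$\sum_jO(mr_{j-1}^{-\delta}r_j^{o(1)})=O(m)$.

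A circulation on $G_{j-1}$, restricted to $G_{j-1}[P]$, has a demand supported on
$\partial P$. This demand can be routed in $H_P$ with no larger congestion. Doing
so for all $P$ gives a circulation on $G_j$. The circulations obtained in this
way at all higher levels are the \textbf{lifts} of the original one.

The last component uses only deterministic testers. It is fast on the coarse
graphs, and it is fast on $G$ when the solution is small.

\begin{lemma}
\label{lem:correct}
Let $0\le j<J$ and $0<\eta\le1/4$. Suppose bounds $-c\le\ell\le u\le c$ on $G_j$
are met by a circulation $g$. Then \textsc{Correct} returns a circulation $g'$ on
$G_j$ with $\ell-\eta c\le g'\le u+\eta c$ in
$mr_j^{-\delta/2}\eta^{-2}\polylog(1/\eta)$ expected time. If $j=0$ and
$B=m+\eta^{-10/\delta}\|g/c\|_1$, the expected time is also at most
$B\polylog(1/\eta)$, and $\E\|g'/c\|_1=O(\eta B)$.
\end{lemma}

As an example, consider a three-dimensional grid. The groups of level $j$ are
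cubes with about $r_j$ edges, and $G_j$ has $O(m/r_j^{1/3})$ edges. We take
$L=\eps^{-O(1)}$. A call to \textsc{Project} uses cubes with $L^{O(1)}$ edges, and
compares the flow in each cube with the flow in its sparsifier by random
testers. The edges of the grid then have width $\polylog L$. The edges of the
coarse graphs have much larger widths, but there are so few of them that their
total weight $\sum\mu_e$ is negligible. After $N$ projections the point is close
to feasible on average, and one call to \textsc{Correct} makes it feasible on
every edge.

\section{Using Approximate Projections}
\label{sec:using}

We first derive the two flow theorems from Lemmas~\ref{lem:project}
and~\ref{lem:correct}. The main step is the analysis of a phase. Its point is
that the error $y-\hat y$ is paired with a single vector, which is fixed before
the testers are drawn. A bound in expectation is then enough.

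\Proofof{Lemma \ref{lem:phase}}
Put $W=\|x^*\|_1$, so that $m\le W\le Lm$. Let $\sigma=1/(8N)$,
$Q_i=\{x:1-i\sigma\le x\le\bar x+i\sigma\}$ and $\tau_t=2^{-t}\sigma/100$. Start
from the constant vector $z_0=50$. For $t=0,\ldots,N-1$ let
\[
(z_{t+1},\hat z_{t+1})=\textsc{Project}(Q_{2t+1},z_t,\tau_t).
\]
By induction $z_t\in Q_{2t}$.

\smallskip\noindent\emph{Distance to $x^*$.}
For $1\le x\le L$ the choice of $\kappa$ gives $D(x,50)\le x/25+4$. Applying
Lemma~\ref{lem:project} to $x^*$ in each round gives, for all $t\le N$,
\begin{equation}
\label{eq:fejer}
\E D(x^*,z_t)\le(1+1/N)^N(W/25+5m)\le W/8+15m .
\end{equation}
By (\ref{eq:pinsker}) with $\tau=1$, this also gives $\E\|z_t\|_1=O(W/\kappa)$.

\smallskip\noindent\emph{Distance to feasibility.}
Let $\Delta_t$ be the minimum of $D(x,z_t)$ over $x\in\cA\cap Q_{2t}$. Condition on
$z=z_t$, and write $\Delta,\tau,y,\hat y$ for
$\Delta_t,\tau_t,z_{t+1},\hat z_{t+1}$. Let $x^\circ$ attain $\Delta$, and let
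$x^\bullet$ minimize $D(\cdot,z)$ over the larger set $\cA\cap Q_{2t+1}$. Put
$\xi=\phi'(x^\bullet)-\phi'(z)$. By optimality there is $\nu$ in the normal cone of
$Q_{2t+1}$ at $x^\bullet$ such that $\xi+\nu$ is orthogonal to $\cA-\cA$. The point
$x^\circ$ is at distance at least $\sigma$ from every facet of $Q_{2t+1}$. With
(\ref{eq:three}) this gives
\[
\sigma\|\nu\|_1\le\langle\nu,x^\bullet-x^\circ\rangle
=\langle\xi,x^\circ-x^\bullet\rangle\le D(x^\circ,z)=\Delta .
\]
Since $\phi''\le6$ on $[1/2,\infty)$, we have $\xi_e^2\le12D(x^\bullet_e,z_e)$, and
so $\|\xi\|_1\le\sqrt{12m\Delta}$. By convexity, and because
$\hat y,x^\bullet\in\cA$,
\[
D(y,z)-D(x^\bullet,z)\ge\langle\xi,y-x^\bullet\rangle
=\langle\xi+\nu,y-\hat y\rangle-\langle\nu,y-x^\bullet\rangle .
\]
The last inner product is at most $\tau\|\nu\|_1$, as $y$ is within $\tau$ of
$Q_{2t+1}$. The vectors $\xi$ and $\nu$ depend only on $z$. Part~1 of
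Lemma~\ref{lem:project} therefore gives
$\E D(y,z)\ge D(x^\bullet,z)-\tau\|\xi\|_1-2\tau\|\nu\|_1$. Subtracting this from
Part~2 for $x^\bullet$,
\[
\E\Delta_{t+1}\le\E D(x^\bullet,y)
\le\frac\Delta N+\tau^2m+\tau\sqrt{12m\Delta}+\frac{2\tau\Delta}\sigma
\le\frac\Delta8+4^{-t}m .
\]
Here we used $N\ge100$ and $\tau\sqrt{12m\Delta}\le\Delta/16+48\tau^2m$. By
induction $\E\Delta_t\le4^{-t}(\Delta_0+8m)=O(4^{-t}W)$. The time bound of
Lemma~\ref{lem:project}, applied to $x^\bullet$, shows that each round takes
$W\polylog L$ expected time.

\smallskip\noindent\emph{Correction.}
Now let $x^\circ$ attain $\Delta_N$. By (\ref{eq:pinsker}) with $\tau=2^{-N}$ and
Part~1 of Lemma~\ref{lem:project},
\[
\E\|x^\circ-\hat z_N\|_1=O(2^{-N}Lm/\kappa)=O(mL^{-80/\delta}).
\]
Also $\|x^\circ-\hat z_N\|_\infty\le L^4$. Hence the circulation
$g=a(x^\circ-\hat z_N)/L^5$ meets the bounds
\[
|g|\le c,\qquad 3/4\le\hat z_N+L^5g/a\le\bar x+1/4,
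\]
which are known to the algorithm. Run \textsc{Correct} on these bounds with $j=0$
and $\eta=L^{-8}$, and return $x=\hat z_N+L^5g'/a\in\cA$. Since $c/a\le L$, we
have $1/2\le x\le\bar x+1$. Since $\E B=O(m)$, the call takes $m\polylog L$
expected time and $\E\|x-z_N\|_1=O(m/L^2)$. Finally, $\ln w\le w/2$ gives
$x^*_e/z\le2D(x^*_e,z)+2$ for every $z>0$. With (\ref{eq:fejer}) we get
\[
\E\sum_e\frac{x^*_e}{x_e}\le2\E D(x^*,z_N)+2m+4L\,\E\|x-z_N\|_1\le W/4+O(m).
\]
\QED

\Proofof{Theorem \ref{thm:circulation}}
Replace each edge $e=vw$ by two edges of capacity $c_e$ that point from $v$ and
from $w$ to a new vertex, with lower bounds $\ell_e$ and $-u_e$. Boundaries do not
change. Only lower bounds remain, and some circulation $f^*$ has
$\ell\le f^*\le c$. We may assume that $\eps$ is below a suitable constant. Put
$T=\lceil\log_2(2/\eps)\rceil$ and $L=300\cdot27^T$.

We maintain a circulation $f_t$ with slacks $a_t=f_t-\ell+2^{1-t}c$, starting from
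$f_0=0$. Given $a=a_t$, let $x$ be the output of \textsc{Phase} and set
$f_{t+1}=(f_t+f(x))/2$. Then $a_{t+1}=a_tx/2$. The bounds on $x$ give
$4^{-t}c\le a_t\le3\cdot27^tc$ by induction, so the slacks stay in the required
range. In particular $a_T>0$, which means $f_T\ge\ell-\eps c$.

In phase $t$, Lemma~\ref{lem:phase} applies to $x^*=1+(f^*-\ell)/a_t$. Let $W_t$ be
its $\ell_1$ norm. Then $W_0\le3m$ and $W_{t+1}\le m+2\sum_ex^*_e/x_e$. Hence
$\E W_{t+1}\le\E W_t/2+O(m)$, and $\E W_t=O(m)$ for all $t$. The $T$ phases take
$m\polylog(1/\eps)$ expected time in total.
\QED

For maximum flow we also need an initial estimate of the value. A direct binary
search would cost a factor that grows with $m$, so we obtain the estimate from
the coarse graphs.

\Proofof{Theorem \ref{thm:main}}
Add an edge from $t$ to $s$. Below level $J$, make it a group by itself that is
its own sparsifier. This adds at most two vertices to each boundary, and the rest
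of the hierarchy does not depend on the capacity of the new edge. Let $F_j$ be the
maximum $s$-$t$ flow in $G_j$ without that edge. Applying
Lemma~\ref{lem:sparsifier} group by group gives $F_{j-1}\le F_j\le\alpha_jF_{j-1}$
for $j<J$.

To test a value $F$ with accuracy $\eta$, give the new edge capacity $F$ and bounds
$[F,F]$, and give the other edges bounds $[-c,c]$. Run a circulation routine, and
stop it after twice its bound on the expected time. If $F$ is at most the maximum
flow, the test succeeds with probability at least $1/2$. A successful test gives,
after scaling, a feasible flow of value at least $F(1-\eta)/(1+\eta)$.

We estimate $F_j$ within a constant factor for $j=J-1,\ldots,0$. At level $j$ we
already know $F_j$ within a factor of $O(r_{j+1})$. This comes from a maximum
bottleneck path if $j=J-1$, and from the estimate of $F_{j+1}$ otherwise. Test
each of the $O(2^j)$ powers of two in this range $j+4$ times, using
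\textsc{Correct} on $G_j$ with $\eta=1/4$. Except with probability $2^{-j-4}$, the
largest successful value lies in $[F_j/2,5F_j/3]$. The total time is
$\sum_jO((j+4)2^jmr_j^{-\delta/2})=O(m)$, and the total failure probability is at
most $1/8$.

Finish with $O(\log(1/\eps))$ steps of binary search on $G$, using
Theorem~\ref{thm:circulation} with accuracy $\eps/4$. Repeat each test
$O(\log(1/\eps))$ times. With probability at least $7/8$ no value $F\le F_0$ is
rejected, and then some $F\ge(1-\eps/2)F_0$ is accepted. Return the best feasible
flow found.
\QED

\section{Converting Flows Between Levels}
\label{sec:converting}

We now write down the systems that are passed to \textsc{Solve}. Their variables
are flows on several levels, and their rows say that each group and its sparsifier
have nearly the same demand. Put $\gamma=\delta/40$.

\begin{lemma}
\label{lem:system}
Let $0\le j\le J$ and $0<\tau\le1/4$. There is a system $S(g/c)\le\tau$ in flows
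$g=(g^{(j)},\ldots,g^{(J-1)})$ on $G_j,\ldots,G_{J-1}$ such that:
\begin{enumerate}
\item A variable of level $i$ occurs in $O(r_i^\gamma\log^2(1/\tau))$ rows. Each of
them has $\ell_1$ norm $O(r_i^\gamma\log^2(1/\tau))$ and $O(r_i^2)$ nonzero entries.
\item A circulation on $G_j$ of congestion at most $1$, together with its lifts,
satisfies the system.
\item If $|g|\le2c$ and $S(g/c)\le3\tau$, we can compute a circulation $\hat g$ on
$G_j$ with $|\hat g-g^{(j)}|\le\tau c$.
\end{enumerate}
Building the system and computing $\hat g$ take
$mr_j^{-\delta/2}\polylog(1/\tau)$ expected time.
\end{lemma}

\Proof
For $j\le i<J$ and $P\in\cD_{i+1}$, take a deterministic tester $R$ for the graph
$G_i[P]\cup H_P$ with error $\zeta=(\tau/r_{i+1})^C$. Let $\Gamma$ be its quality and
put $\omega=5\Gamma\bar\alpha_{i+1}$. Then $\omega=(r_{i+1}\log(1/\zeta))^{o(1)}$, so
$\omega\zeta\le\tau$ for a large enough constant $C$. Let $\varphi$ be the flow that
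equals $g^{(i)}$ on $G_i[P]$ and $-g^{(i+1)}$ on $H_P$. The rows for $P$ are
$\pm\omega R(\varphi/c)\le\tau$. Part~1 and the construction time follow from
Lemma~\ref{lem:tester} and $r_{i+1}=r_i^2$. Part~2 holds because $\varphi$ is then a
circulation.

In Part~3, each $\varphi$ has defect at most
$\Gamma(3\tau/\omega+2\zeta)\le\tau/\bar\alpha_{i+1}$. Starting from the empty graph
$G_J$, we construct circulations $\hat g^{(i)}$ with
$|\hat g^{(i)}-g^{(i)}|\le\tau c/\bar\alpha_i$ for decreasing $i$. Replacing
$g^{(i+1)}$ by $\hat g^{(i+1)}$ raises the defect of $\varphi$ to at most
$2\tau/\bar\alpha_{i+1}$. It also makes the demand of $\varphi$ vanish on the new
vertices of $H_P$. By Lemma~\ref{lem:sparsifier}, this demand can be routed inside
$G_i[P]$ with congestion $2(1+\alpha_{i+1})\tau/\bar\alpha_{i+1}$.
Lemma~\ref{lem:route} finds a routing within twice this bound, which is at most
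$\tau/\bar\alpha_i$. Subtract it from $g^{(i)}$. The result has the same demand on
$G_i[P]$ as $\hat g^{(i+1)}$ has on $H_P$. Summing over $P$ shows that it is a
circulation.
\QED

\Proofof{Lemma \ref{lem:correct}}
Use the variables $x=2+g/c\in[1,3]$ on the levels $i\ge j$, with $z=2$, $\kappa=1$
and $\tau=\eta/3$. Take the rows of Lemma~\ref{lem:system} and the bounds
$\ell/c\le x-2\le u/c$ on level $j$. Theorem~\ref{thm:solver} applies with
$p=O(\log(1/\eta))$ and width $r_i^\gamma\polylog(1/\eta)$ on level $i$. Thus
$\mu_e=\bar\mu r_i^{\delta/2}$ with $\bar\mu=\polylog(1/\eta)$, and
$M=O(\bar\mu mr_j^{-\delta/2})$. Run \textsc{Solve}, and let $g'$ be the circulation
obtained from its output $y$ by Lemma~\ref{lem:system}. It violates the bounds by
at most $3\tau c$.

Let $x$ encode $g$ and its lifts. On $[3/4,13/4]$ we have
$D(w,2)=\Theta((w-2)^2)$. So $D_\mu(x,z)=O(M)$, which gives the first time bound.

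Now let $j=0$. For $P\in\cD_i$, the lift on the $O(r_i)$ edges of $H_P$ has
congestion at most $\max_{e\in P}|g_e/c_e|\le1$. The contribution of level $i$ to
$D_\mu(x,z)$ is therefore
$O(\bar\mu\min(r_i^2\|g/c\|_1,\,mr_i^{-\delta/2}))$. Use the first term when
$r_i\le\eta^{-4/\delta}$ and the second otherwise. This gives
\[
D_\mu(x,z)=O\left(\bar\mu\,(\eta^{-8/\delta}\|g/c\|_1+\eta^2m)\right)
=O(\bar\mu\eta^2B),
\]
and the second time bound follows. Theorem~\ref{thm:solver} also gives
$\E\sum_{e\in E}(y_e-2)^2=O(\eta^2B)$. Since
$|g'_e/c_e|\le\tau+\eta+(y_e-2)^2/\eta$, we get $\E\|g'/c\|_1=O(\eta B)$.
\QED

In \textsc{Project} the entries of a solution can be as large as $L$, and its
lifts to the first few levels may be too heavy. We therefore pass directly from
$G$ to a level with very few edges.

\Proofof{Lemma \ref{lem:project}}
Let $j$ be the first level with $r_j\ge L^{1000/\delta^2}$, or $j=J$ if there is
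none. Then $r_j=L^{O(1)}$, so $\bar\alpha_j\le L$ as $L$ exceeds a constant. We use
the variables $x\in Q$ on $E$. For each edge of $G_j,\ldots,G_{J-1}$ we add a
variable $x_e\in[1,3]$ with $z_e=2$, which stands for the flow $h_e=Lc_e(x_e-2)$.

\smallskip\noindent\emph{The rows.}
For $P\in\cD_j$, give the graph $P\cup H_P$ the capacities $c'=a$ on $P$ and
$c'=c/L^2$ on $H_P$. By Lemma~\ref{lem:sparsifier} on the levels $j,\ldots,1$, and
since $\bar\alpha_j\le L$ and $a\ge c/L$, a demand on $\partial P$ can be routed in
$P$ with no more congestion than in $H_P$. Let $\varphi$ be the flow that equals
$f(x)$ on $P$ and $-h$ on $H_P$. Its congestion is at most $2L^3$ whenever the
variables are within $1/4$ of their box.

Stack $O(\log L)$ independent randomized testers for $P\cup H_P$, each with error
$\zeta=L^{-100/\delta}$, into a matrix $R_P$. Except with probability
$\tau/(48L^3)$, it has quality $\Gamma=\polylog L$. Put $\tau'=\tau/(40\Gamma)$, so
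that $2L^3\zeta\le\tau'$. Take the rows $\pm R_P(\varphi/c')\le\tau'$ for all $P$.
Add the system of Lemma~\ref{lem:system} for $h/L$ with parameter $\tau'/L^3$,
multiplied by $L^3$. Whatever testers were drawn, each $x\in\cA\cap Q$ extends to a
solution of all the rows by the lifts of $f(x)$.

\smallskip\noindent\emph{The projection.}
Theorem~\ref{thm:solver} applies with tolerance $\tau'$ and some $p=O(\log L)$ with
$p\ge N$. The edges of $E$ get a common width $\polylog L$, and those of level
$i\ge j$ get width $L^4r_i^\gamma$. The added variables have total weight
\[
\sum_e\mu_e=\sum_{j\le i<J}O\left(L^{80}mr_i^{-\delta/2}\right)
=O\left(mL^{-420/\delta}\right)\le\tau'^2m .
\]
Each of them contributes at most $\mu_e$ to $D_\mu(x,z)$. Let $y$ be the output of
\textsc{Solve} restricted to $E$. Dividing the guarantee of
Theorem~\ref{thm:solver} by the common weight of the edges of $E$ gives the
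inequality in Part~2. The time bound follows in the same way, and the steps below
add only $m\polylog L$ expected time.

\smallskip\noindent\emph{The point $\hat y$.}
Lemma~\ref{lem:system} turns the output flow $h$ into a circulation $\hat h$ on
$G_j$ with $|\hat h-h|\le\tau'c'$. Let $d_P$ be the demand of the flow that equals
$f(y)$ on $P$ and $-\hat h$ on $H_P$. This flow has congestion at most $3L^3$. If
$R_P$ has quality $\Gamma$, its defect is at most $4\Gamma\tau'+\tau'\le5\Gamma\tau'$.
The demand $d_P$ vanishes on the new vertices of $H_P$. So it can be routed inside
$P$ with congestion $6L^3$ in all cases, and with congestion $10\Gamma\tau'$ in the
good case.

Run Lemma~\ref{lem:route} on $d_P$ until the congestion is at most $12L^3$, run it
$O(\log L)$ more times, and keep the best flow. Subtracting these flows from $f(y)$
leaves a flow with the same demand as $\hat h$. This is a circulation $f(\hat y)$.
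For each edge, $|y_e-\hat y_e|\le12L^3$ always, and
$|y_e-\hat y_e|\le20\Gamma\tau'=\tau/2$ except with probability $\tau/(24L^3)$. This
proves Part~1.
\QED

\section{Comments / Future Work}
\label{sec:comments}

Figure~\ref{fig:costs} collects the costs. The coarse levels contribute a
convergent series in every row, which is why no function of $n$ appears.

\begin{figure}[ht]
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Procedure & Number of calls & Cost per call\\
\hline\hline
Hierarchy of sparsifiers & $1$ & $O(m)$\\
Estimate of the flow value & $1$ & $O(m)$\\
\textsc{Phase} & $O(\log(1/\eps))$ per circulation & $m\polylog(1/\eps)$\\
\textsc{Project} & $O(\log(1/\eps))$ per phase & $m\polylog(1/\eps)$\\
\textsc{Correct} & $1$ per phase & $m\polylog(1/\eps)$\\
\hline
\end{tabular}
\caption{Expected costs of the components.}
\label{fig:costs}
\end{center}
\end{figure}

We have not optimized the exponent of $\log(1/\eps)$, which is large, and we have
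not analyzed finite precision. The natural next target is $O(m\log(1/\eps))$, the
bound known for planar Laplacian systems \cite{KM07}. We do not reach it. It would
call for phases of cost $O(m)$, whereas our groups must have $\eps^{-\Theta(1)}$
edges before their sparsifiers become negligible. Exact maximum flow in linear
time also remains open, as far as we know even on planar graphs.

\appendix

\section{Algorithm for Approximate Projections}
\label{sec:solver}

We prove Theorem~\ref{thm:solver}. The algorithm couples a position $y$ with a
mirror iterate $v\in Q$, as in accelerated coordinate descent \cite{AO17,FR15}. It
runs in continuous time with Poisson clocks, as in \cite{Even21}. Adapting the
sampling rates to an $\ell_1$ geometry, and stopping at a random time to control
both divergences, are ideas we take from \cite{Wic26}.

\subsection{The Process}

Initially $y=v=z$. We index variables by $e$ and rows by $i$, and discard zero
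rows. At time $t$ let
\[
\rho_i=\frac{A_iy-b_i-\exp(-t)\max(A_iz-b_i,0)}{\tau},\qquad
q_i=\max\left(1,\frac1{1-\rho_i}\right).
\]
Then $\rho\le0$ at time $0$, and we will see that $\rho<1$ at all times. With the
barrier $\theta(\rho)=(1-\rho)^{-p}$, define
\[
F=D_\mu(y,z)+\tau^2\sum_i\theta(\rho_i),\qquad
g_e=\frac{\partial F}{\partial y_e}
=\mu_e(\phi'(y_e)-\phi'(z_e))+\tau\sum_iA_{ie}\theta'(\rho_i).
\]
Between jumps, $v$ is constant and $y$ drifts by $\dot y=v-y$. Then
$\dot\rho_i=(A_iv-b_i)/\tau-\rho_i$. So $y_e$ and $\rho_i$ can be evaluated in
constant time from values stored at their last jump, and $|\dot\rho_i|$ decays like
$\exp(-t)$.

Variables and rows are both called \textbf{items}. Their \textbf{loads} are
\[
w_e=n_e^{10}\left(1+v_e+\frac{|v_e-z_e|+|y_e-z_e|}\tau\right),\qquad
w_i=q_i^{p-1}+q_i|\dot\rho_i| .
\]
To \textbf{refresh} an item is to store the power of two $\hat w\in[2w,4w)$, and to
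set a timer that refreshes the item again after time $1/(8p\hat w)$. If row $i$ has
$k_i$ nonzero entries, put $\pi_{ie}=(|A_{ie}|/n_e+1/k_i)/2$ for each of them, so
that $\sum_e\pi_{ie}\le1$. Let
\[
\lambda_e=\hat w_e+n_e^{-2}\sum_i\pi_{ie}\hat w_i .
\]
The algorithm is shown in Figure~\ref{fig:solve}. Variable $e$ jumps at rate exactly
$\lambda_e$.

\begin{figure}[ht]
\begin{center}
\fbox{\parbox{0.93\textwidth}{
\textsc{Solve}
\begin{enumerate}
\item Set $y=v=z$ and refresh all items. Let $T=3p^2+2p$, and draw $t^*$ uniformly
from $[2p,T]$.
\item Let $y$ drift. Each item fires at rate $\hat w$. A variable that fires selects
itself. A row $i$ that fires selects variable $e$ with probability
$\pi_{ie}/n_e^2$, and otherwise selects nothing.
\item When $e$ is selected, let $v_e^+$ be $v_e\exp(-g_e/(\mu_e\lambda_e))$ clipped to
its interval in $Q$. Add $(v_e^+-v_e)/\lambda_e$ to $y_e$ and set $v_e=v_e^+$. Refresh
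$e$ and the rows that contain it.
\item Return $y$ at time $t^*$.
\end{enumerate}}}
\caption{The projection algorithm.}
\label{fig:solve}
\end{center}
\end{figure}

\begin{lemma}
\label{lem:drift}
The drift keeps $\rho<1$, and every item has $\hat w/8\le w\le\hat w$ between
refreshes.
\end{lemma}

\Proof
Consider a row, with its values at a refresh. Its timer runs for at most
$1/(16pw_i)$, so $\rho_i$ moves by at most $1/(16pq_i)$. Hence
$1/q_i=\min(1,1-\rho_i)$ changes by a factor within $1\pm1/(16p)$, and $w_i$ by a
factor of less than $2$. For a variable,
$|\dot w_e|\le n_e^{10}|v_e-y_e|/\tau\le w_e$, with the same conclusion.
\QED

\subsection{Accuracy}

Fix $x$ with $Ax\le b$, and define the energy
$\cE=F+\sum_e\mu_e\KL(x_e,v_e)\ge0$.

\begin{lemma}
\label{lem:jump}
A jump at $e$ keeps $\rho<1$ and changes each $q_i$ by at most a factor of $2$. It
increases $\cE$ by at most $-g_e(v_e-x_e)/\lambda_e$.
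\end{lemma}

\Proof
Drop the subscript $e$, and put $\Lambda=\lambda^{1/(p-1)}\geq 1$. Sums are over the
rows that contain $e$. We have $\pi_{ie}\ge1/(2n^p)$, $|A_{ie}|\le2n\pi_{ie}$ and
$\sum_i\pi_{ie}q_i^{p-1}\le n^2\lambda$. Therefore
\begin{equation}
\label{eq:rows}
q_i\le n^2\Lambda,\qquad\sum_i|A_{ie}|q_i^{p-1}\le2n^3\lambda,\qquad|A_{ie}|\le n.
\end{equation}
The rows of $Q$ keep $y\ge1/4$, where $\phi''\le20$. Also
$|y-z|\le\tau\lambda/n^{10}$, $\theta'(\rho_i)\le pq_i^{p+1}$ and $p\le n$. So
\[
s:=\frac{|g|}{\mu\lambda}\le\frac{20\tau}{n^{10}}+\frac{2\tau n^8\Lambda^2}{n^{20}}
\le\frac{\tau\Lambda^2}{n^2}.
\]
Let $V=\max(v,v^+)$, so that $|v^+-v|\le sV$. We claim that
\begin{equation}
\label{eq:V}
V\Lambda^3\le\lambda/n^5 .
\end{equation}
If $\Lambda\le16$, then $s\le1$ and $V\le3v\le3\lambda/n^{10}$, which suffices as
$n\ge100$. If $\Lambda>16$, then $V\le2^p\le2\lambda^{1/4}$ and
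$V\Lambda^3\le\sqrt\lambda$, which suffices as $\lambda\ge n^{10}$.

By (\ref{eq:V}), $y$ moves by at most $sV/\lambda\le\tau/(n^7\Lambda)$. So $\rho_i$
moves by at most $1/(n^6\Lambda)\le1/(4pq_i)$, which proves the first sentence of the
lemma. Along the jump $\theta''\le2p(p+1)q_i^{p+2}\le 3n^2q_i^{p+2}$. By
(\ref{eq:rows}) and (\ref{eq:V}),
\[
\frac{\partial^2F}{\partial y^2}\le20\mu+6n^{12}\Lambda^3\lambda
\le\frac{\mu\lambda^2}V .
\]
Thus $F$ increases by at most $g(v^+-v)/\lambda+\mu(v^+-v)^2/(2V)$.

The point $v^+$ minimizes $g\xi/\lambda+\mu\KL(\xi,v)$ over $\xi$ in an interval that
contains $x$. Its optimality condition gives
\[
\mu\KL(x,v^+)-\mu\KL(x,v)\le-\frac{g(v^+-x)}\lambda-\mu\KL(v^+,v)
\le-\frac{g(v^+-x)}\lambda-\frac{\mu(v^+-v)^2}{2V}.
\]
Adding the two bounds completes the proof.
\QED

We now account for the drift. We have $\dot\rho_i\le A_i(v-x)/\tau-\rho_i$, and
$-\rho\,\theta'(\rho)\le1$ for all $\rho<1$. There are at most $M$ rows. Hence
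\[
\dot F\le\langle g,v-x\rangle
-\sum_e\mu_e(\phi'(y_e)-\phi'(z_e))(y_e-x_e)+\tau^2M .
\]
By Lemma~\ref{lem:jump}, the jumps change $\cE$ at an expected rate of at most
$-\langle g,v-x\rangle$, which cancels the first term. Put $U=D_\mu(x,z)+\tau^2M$.
The initial energy is at most $pU$, since $\KL\le pD$. By (\ref{eq:three}) and
Dynkin's formula,
\begin{equation}
\label{eq:energy}
\E\,\cE(t)+\E\int_0^t\left(D_\mu(x,y)+D_\mu(y,z)\right)dt'\le(p+t)U .
\end{equation}
Formally, we first prove (\ref{eq:energy}) for the process stopped after a fixed
number of firings and refreshes. The work bound below is uniform in this number. So
there are almost surely finitely many events before time $T$, and Fatou's lemma
removes the stopping.

Taking $t=T$ and averaging over $t^*$ gives the inequality in
Theorem~\ref{thm:solver}, because $(T+p)/(T-2p)=1+1/p$. Since $\rho<1$ and
$\exp(-2p)\,2^p\le\tau$, the output has $Ay\le b+2\tau$. The rows of $Q$ are satisfied
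by $z$, so they are violated by at most $\tau$.

\subsection{Running Time}

A priority queue over all items would cost a factor logarithmic in their number.
Instead we keep the items with $\hat w=2^k$ in a bucket $k$, as in \cite{MVN03}. A
bucket has an array for uniform sampling, and a linked list of timers. The list is
sorted because all its timers have the same length. For each $k$ we store the total
rate and the earliest timer over the buckets with index at least $k$. Inserting or
deleting an item of bucket $k$ takes $O(k)$ time. So does finding it as the next to
fire or expire, by scanning upward from the first bucket. A row selects a variable
in constant time from a precomputed alias table.

By Lemma~\ref{lem:drift}, the firings and timers of an item cost
$O(pw\log(2w))=O(p^2w^{1+1/p})$ per unit time. A jump at $e$ touches at most $n_e$
rows. Each has $\hat w_i\le2n_e^{p+2}\lambda_e$, and its $|\dot\rho_i|$ changes by at
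most $n_e2^{2p+1}$. So the jump costs $O(n_e(p\log n_e+\log\lambda_e))$, and the
jumps at $e$ cost $O(pn_e\log n_e\cdot\lambda_e^{1+1/p})$ per unit time. As
$\lambda_e$ is a sum of at most $n_e+1$ terms,
\[
\lambda_e^{1+1/p}\le(n_e+1)^{1/p}
\Big(\hat w_e^{1+1/p}+n_e^{-2}\sum_i\pi_{ie}\hat w_i^{1+1/p}\Big).
\]
The total work per unit time is therefore
\begin{equation}
\label{eq:work}
O(p^2)\Big(\sum_en_e^2w_e^{1+1/p}+\sum_iw_i^{1+1/p}\Big).
\end{equation}

Let $u_e=1+v_e+(|v_e-z_e|+|y_e-z_e|+|x_e-z_e|)/\tau$. Then $u_e\le2^{3p}$, so
$n_e^2w_e^{1+1/p}=O(\mu_eu_e)$. For a row, comparing $|\dot\rho_i|$ with $q_i^{p-2}$
gives $w_i^{1+1/p}=O(q_i^p+|\dot\rho_i|^{1+3/p})$. Since
$\max(A_iz-b_i,0)\le|A_i(z-x)|$, we have $|\dot\rho_i|\le\sum_e|A_{ie}|u_e$. Jensen's
inequality with the weights $|A_{ie}|/n_e$ then gives
\[
\sum_i|\dot\rho_i|^{1+3/p}
\le\sum_i\sum_e\frac{|A_{ie}|}{n_e}(n_eu_e)^{1+3/p}=O\Big(\sum_e\mu_eu_e\Big).
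\]
Also $\sum_iq_i^p\le M+\cE/\tau^2$. Finally, applying (\ref{eq:pinsker}) to the pairs
$(x_e,z_e)$, $(y_e,z_e)$ and $(x_e,v_e)$ gives
\[
\sum_e\mu_eu_e=O\Big(\sum_e\mu_ez_e+p\,(\cE+D_\mu(x,z))/\tau^2\Big).
\]
Substitute these bounds into (\ref{eq:work}), take expectations using
(\ref{eq:energy}), and integrate up to $T$. As $M\le2\sum_e\mu_ez_e$, the expected
work is $p^{O(1)}(\sum_e\mu_ez_e+D_\mu(x,z)/\tau^2)$. This also covers the
initialization, and proves Theorem~\ref{thm:solver}.
\QED

\section{Vertex Sparsifiers and Testers}
\label{sec:sparsify}

The capacities within a group need not be polynomially related, so
Lemma~\ref{lem:trees} does not apply directly. We use the standard remedy of
contracting heavy edges and deleting light ones at each scale. Let $H$ have $k\ge2$
edges and put $Y=k^2$. The \textbf{class} of an edge is $\lfloor\log_Yc_e\rfloor$.
The graphs $H_i$ below are built by one pass of union-find over the classes in
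decreasing order. Their loops and isolated vertices are not stored.

\Proofof{Lemma \ref{lem:sparsifier}}
Obtain $H_i$ by contracting the classes above $i+1$ and deleting those below $i-1$.
Each edge occurs in at most three of these graphs. Rescale each of them to have
capacities in $[1,Y^3]$, apply Part~1 of Lemma~\ref{lem:trees} to their disjoint
union, and undo the scaling. Let $\alpha$ be the quality.

Call a vertex of $H_i$ a terminal if it contains a vertex of $Z$, and identify it with
one such vertex. In each tree, keep the subtree spanned by the terminals and suppress
the other vertices of degree two. Cap the capacities at $kY^{i+1}$ and then double
them. Let $T_i$ be the forest obtained from $H_i$, and let $H'$ be the union of the
$T_i$, which share only vertices of $Z$.

A component with $t\ge1$ terminals contributes at most $2(t-1)$ edges. Let $N_i$ be
the number of components that meet $Z$ in the graph on $V(H)$ formed by the classes at
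least $i$. The sum of $t-1$ over the components of $H_i$ is $N_{i+2}-N_{i-1}$. So $H'$
has at most $6|Z|$ edges.

Fix a partition of $Z$ into two sides. Let $\lambda$ and $\lambda_i$ be the minimum
cuts between them in $H$ and in $T_i$. The minimum cut in $H'$ is $\sum_i\lambda_i$,
and it suffices to show $\lambda\le\sum_i\lambda_i\le O(\alpha)\lambda$. If
$\lambda=0$, every $\lambda_i$ is $0$. Otherwise let $X$ be a minimum cut in $H$, and
let $i$ be the highest class that crosses it. Then $Y^i\le\lambda\le kY^{i+1}$.

No vertex of $H_i$ contains vertices from both sides, and the deleted edges have total
capacity at most $kY^{i-1}\le\lambda/2$. So the minimum cut in $H_i$ is at least
$\lambda/2$, and $\lambda_i\ge\lambda$. For $i'\ge i-1$, the set $X$ is a cut of
$H_{i'}$. Thus $\lambda_{i'}\le2\alpha\lambda$, and $\lambda_{i'}=0$ if $i'\ge i+2$.
The forests with $i'\le i-2$ have total capacity $O(k^2Y^{i-1})=O(\lambda)$.
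\QED

\Proofof{Lemma \ref{lem:tester}}
Let $l=\lceil\log_2(1/\zeta)\rceil+2$. For each nonempty class $i$, now obtain $H_i$
by contracting the classes above $i$ and deleting those below $i-l$. Give an edge of
$H_i$ the capacity $\max(1,c_e/Y^{i-1})$. The disjoint union $\tilde H$ of these
graphs has $O(K)$ edges, with capacities in $[1,Y^2]$. Apply Lemma~\ref{lem:trees}
to it, and let $\alpha$ be the quality. A flow $f$ on $H$ gives a flow on $\tilde H$
that is $f_e/Y^{i-1}$ on the copy of $e$ in $H_i$. Let $\tilde d$ be its demand.

Root each tree and decompose it into heavy paths. For each heavy path and each power
of two $u$, list the edges of the path with capacity in $[u,2u)$ from the bottom up.
The sets of graph vertices below them form a chain
$\emptyset=S_0\subseteq S_1\subseteq\cdots$. Take the sets $S=S_b\setminus S_a$ for
all dyadic intervals $(a,b]$. Each has $\capa(S)\le4u$ in $\tilde H$, and each $S_b$
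is a disjoint union of $O(\log K)$ of them. A vertex lies in $O(\log^3K)$ of the sets
over all lists.

For each such set with $\capa(S)>0$, the matrix $R$ has the row that maps $f/c$ to
$\tilde d(S)/\capa(S)$. These rows have $\ell_1$ norm at most $1$, and each column has
$O(l\log^3K)$ nonzero entries. The edges deleted from $H_i$ have total capacity at most
$kY^{i-l}\le\zeta Y^{i-1}$. So $|\tilde d(S)|\le\zeta\|f/c\|_\infty$ if $f$ is a
circulation, while $\capa(S)\ge1$. Thus $R$ is a tester with the stated sparsity, even
when the trees fail to have quality $\alpha$.

Suppose they have quality $\alpha$. Let $f$ have demand $d$, and put
$\eta=\|R(f/c)\|_\infty$. The demand $\tilde d$ below a tree edge is at most
$O(\eta\log K)$ times the capacity of that edge, in absolute value. Hence
$\opt_{\tilde H}(\tilde d)=O(\alpha\eta\log K)$. Let $X$ be a cut of $H$, and let $i$
be the highest class that crosses it. Then $X$ is a cut of $H_i$, where its capacity is
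at most $\capa(X)/Y^{i-1}+k\le2\capa(X)/Y^{i-1}$. Adding back the deleted edges,
\[
|d(X)|\le O(\alpha\eta\log K)\capa(X)+\zeta\|f/c\|_\infty\capa(X).
\]
So $R$ has quality $O(\alpha\log K)$.
\QED

\section{Finding Recursive Divisions of Minor-Free Graphs}
\label{sec:minorfree}

The following construction adapts the contraction method of \cite{HKRS97,RW09,TM09} to
our sequence of group sizes.

\begin{lemma}
For fixed $h$, a recursive division with exponent $1/8$ of a connected simple
$K_h$-minor-free graph can be computed in $O(n)$ time.
\end{lemma}

\Proof
We first shrink the graph. Take a maximal matching and let $X$ be its vertex set. The
other vertices have only $O(|X|)$ distinct neighborhoods. To see this, contract them
into neighbors for as long as this creates a new edge inside $X$. That happens
$O(|X|)$ times. The remaining neighborhoods are cliques in a graph on $X$ of bounded
degeneracy, and there are $O(|X|)$ such cliques.

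Now contract the matching, and merge disjoint pairs of unmatched vertices with equal
neighborhoods, found by radix sorting. In linear time this gives a minor with a
constant fraction fewer vertices. Let $G^{[j]}$ be the graph after $2^{j-2}$ such
steps. It has size $O(1+n/r_j^{c})$ for a constant $c>0$, and each of its vertices
stands for at most $r_j^{1/4}$ vertices of $G$. All these graphs are built in $O(n)$
time.

Next we refine regions for $j=J-1,J-2,\ldots$, starting from a single region. Expand
each region of level $j+1$ to a subgraph of $G^{[j]}$. An edge follows its image in
$G^{[j+1]}$, and the edges inside a merged vertex go to one region containing that
vertex. Split a region with $k$ vertices repeatedly by $O(\sqrt k)$-separators, found
in linear time \cite{BKLLM26}, until each part has at most $r_j^{3/4}$ vertices.
Separator vertices are kept on both sides, and each edge on one. This takes
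$O(k\log k)$ time and creates $O(k/r_j^{3/4})$ further regions and $O(k/r_j^{3/8})$
further copies of vertices \cite{Fre87}. Once $r_j$ falls below a constant, we reuse
the last division.

A region of level $j$ stands for at most $r_j$ vertices of $G$, and hence for $O(r_j)$
edges. Counted in vertices of $G$, level $j$ multiplies the total size of the regions
by $1+O(r_j^{-1/8})$. That total is therefore $n+O(n/r_j^{1/8})$, and the total
boundary is at most twice the excess over $n$. Level $j$ takes time
$O((n/r_j^{c}+n/r_j^{1/8})\log r_{j+1})$, which sums to $O(n)$.
\QED

\end{document}
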